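# Spin waves throughout the ordered phase: free-field limits for O(N) models in dimension d ≥ 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Gaussian spin-wave conjecture for the classical O(N) model on $\mathbb Z^d$, for all $d\ge3$, all $N\ge2$ and every temperature with positive spontaneous magnetization. The transverse two-point function is asymptotic to a positive multiple of $|x|^{2-d}$, and the rescaled spin field converges to a Gaussian free field. For the XY and Villain models this holds in the usual magnetized state. For $N\ge3$ it holds in an ergodic state of maximal magnetization that we construct. The main step is a limit theorem for stationary fields of finite variance that are reflection positive in all mirrors of the cubic lattice. No expansion or renormalization is used.

## 1. Introduction

Fix $d\ge3$ and $\beta>0$, and let $\rho$ be a compactly supported probability measure on $\mathbb R^N$. We consider Gibbs measures for the formal weight

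$$\exp\Big(\beta\sum_{\text{edges }xy}S_x\cdot S_y\Big)\prod_{x\in\mathbb Z^d}\rho(dS_x).\tag{1.1}$$

The O(N) model has $\rho$ uniform on the unit sphere, and $N=2$ is the XY model. The Villain model has spins $S_x=(\sin\vartheta_x,\cos\vartheta_x)$ and edge weights $\sum_{j\in\mathbb Z}e^{-\beta(\vartheta_x-\vartheta_y+2\pi j)^2/2}$. The spontaneous magnetization $m(\beta)$ of the O(N) model is the right derivative of the pressure in the external field at zero. It is positive for large $\beta$ [FSS].

Let $\mathcal G(x)=\frac{\Gamma(d/2-1)}{4\pi^{d/2}}|x|^{2-d}$ be the Green function of $-\Delta$ on $\mathbb R^d$. For a Schwartz function $f:\mathbb R^d\to\mathbb R^N$ and a positive semidefinite matrix $Z$, put

$$\Phi_L(f)=L^{-\frac{d+2}2}\sum_xf(x/L)\cdot(S_x-\mathbb ES_x),\qquad Q_Z(f)=\iint f(x)\cdot Zf(y)\,\mathcal G(x-y)\,dx\,dy .$$

The spin-wave conjecture predicts that a magnetized state has the following two properties, with $Z$ nondegenerate in the directions transverse to the magnetization.

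**(F1)** $\operatorname{Cov}(S_0,S_x)=(Z+o(1))\,\mathcal G(x)$ as $|x|\to\infty$.

**(F2)** For every $f$, $\Phi_L(f)$ converges in law to $\mathcal N(0,Q_Z(f))$ as $L\to\infty$, and its variance converges to $Q_Z(f)$.

### Previous results

Sharp asymptotics were known only at very low temperature.

- Balaban and O'Carroll [BO], using Balaban's multiscale analysis, obtained the transverse asymptotics for $N$-vector models at sufficiently large $\beta$. They also showed that the longitudinal correlation decays faster.
- Dario and Wu [DW1] proved (F1), with a power-law error, for the Villain model at sufficiently large $\beta$, and posed the XY case as a problem. They bounded the longitudinal correlation in [DW2].
- The infrared bound and Mermin's inequality give upper and lower bounds with different constants [FSS, Me, BFLLS].
- Qiu [Q] proved for $d=3$, at every temperature, that subsequential scaling limits of reflection positive two-point functions are rotation invariant. This does not determine the radial profile or show that the limit is unique.
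- Gaussian limits of the field were known when $\beta\to\infty$ [NW, GO] or $N\to\infty$ (see [JHL]).

### New results

Write $\mathbf e=(0,\dots,0,1)\in\mathbb R^N$.

**Theorem 1.** *Let $d\ge3$.*

*(i) Let $N\ge2$, and let $\beta$ be any inverse temperature with $m=m(\beta)>0$. The O(N) model has a translation-ergodic Gibbs measure with mean $m\mathbf e$, invariant under the group $O(N-1)$ fixing $\mathbf e$, that satisfies (F1) and (F2) with*

$$Z=\operatorname{diag}(Z_\perp,\dots,Z_\perp,Z_\parallel),\qquad \frac{m^2}\beta\le Z_\perp\le\frac1\beta,\qquad Z_\parallel\ge0 .$$

*(ii) For the XY and Villain models, the infinite-volume state with boundary condition $\vartheta=0$ satisfies (F1) and (F2) at every $\beta$, with $Z=\operatorname{diag}(Z_\perp,Z_\parallel)$. Moreover $Z_\perp>0$ whenever its magnetization $m$ is nonzero.*

In particular, in these magnetized states,

$$\mathbb E[S^1_0S^1_x]\sim Z_\perp\mathcal G(x),\qquad \mathbb E[S_0\cdot S_x]-m^2\sim\big((N-1)Z_\perp+Z_\parallel\big)\mathcal G(x).$$

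Theorem 1 rests on a general limit theorem. Call the vectors $\pm e_i$ and $\pm e_i\pm e_j$ ($i\neq j$) of $\mathbb Z^d$ *roots*. For a root $n$ put $n^\vee=2n/|n|^2$ and

$$\theta_{n,c}(x)=x-(x\cdot n-c)\,n^\vee .$$

This reflection is a *site mirror* if $c\in\mathbb Z$, and a *bond mirror* if $n=\pm e_i$ and $c\in\mathbb Z+\frac12$. A measure is *reflection positive* for $\theta=\theta_{n,c}$ if it is $\theta$-invariant and $\mathbb E[F\,\theta F]\ge0$ for all bounded real functions $F$ of the spins in $\{x\cdot n\ge c\}$.

We call a measure *mirror positive* if it is translation invariant and reflection positive for every site mirror. We call it *even-ergodic* if it is ergodic under translations by the even lattice $\{x:\sum x_i\in2\mathbb Z\}$. Write $(-1)^x=(-1)^{x_1+\dots+x_d}$.

**Theorem 2.** *Let $d\ge3$, and let $(S_x)$ be an $\mathbb R^N$-valued, mirror positive, even-ergodic field with $\mathbb E|S_0|^2<\infty$. There are positive semidefinite matrices $Z,Z'$ such that (F2) holds and*

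$$\operatorname{Cov}(S_0,S_x)=\big(Z+(-1)^xZ'+o(1)\big)\mathcal G(x).\tag{1.2}$$

*If the field is also reflection positive for the bond mirrors, then $Z'=0$.*

Periodic boundary conditions do not give reflection positivity in all mirrors at once. The next theorem removes this obstacle without correlation inequalities. For spins of variable length it gives the Goldstone picture in every translation-invariant pure phase.

**Theorem 3.** *Suppose that the support of $\rho$ has nonempty interior. Then every translation-invariant Gibbs measure for (1.1) is mirror positive. If it is even-ergodic, Theorem 2 applies, and $Z$ is positive definite on the space*

$$\{A\,\mathbb ES_0:\ A^{\mathsf T}=-A,\ e^{tA}\text{ preserves }\rho\text{ for all }t\}.$$

Theorem 2 also has a consequence at criticality.

**Corollary 4.** *The critical nearest-neighbour Ising model satisfies (F1) and (F2) with $Z>0$ in every dimension $d\ge5$.*

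Here Gaussianity of subsequential limits is due to Aizenman and Fröhlich (see [ADC]), and the order of the two-point function was determined in [DP]. Its exact asymptotics were known for sufficiently large $d$ [Sa].

**What is not proved.** We obtain no rate of convergence. We do not prove the expected identity $Z_\parallel=0$. For $N\ge3$, Theorem 1 concerns a state that we construct, and uniqueness of the magnetized state is a separate open problem (see [GM]).

### Method and credit

Section 3 proves (1.2) by a concavity argument in Fourier space. Spectral representations in the axial and diagonal directions are standard (see [ADC]), and Qiu [Q] used their combination to obtain rotation invariance. Reflection positivity and spectral measures also enter the planar free-field limit of [DKLM].

Section 4 proves (F2), one coordinate direction at a time, by an argument modelled on Kipnis and Varadhan [KV]. The result is a lattice relative of the Jost–Schroer–Pohlmeyer theorem [P].

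Section 5 proves that Gibbs measures are mirror positive. The idea that a Gibbs measure can be determined by two adjacent planes is due to Kuik [K], for finite spin spaces and invertible transfer matrices. For the O(N) model in $d=3$, Qiu [Q] selects variationally a state whose two-point function is reflection positive in both families of mirrors. We need positivity for all observables.

## 2. Consequences of reflection positivity

Write $\tau_v$ for translation, so that $\tau_vS_x=S_{x+v}$. The composition $\theta_{n,1}\theta_{n,0}$ is the translation by $n^\vee$.

**Lemma 5.** *Let $\mu$ be translation invariant and reflection positive for $\theta=\theta_{n,c}$. Let $F\in L^2$ be real with $\tau_vF=F$, where $v\cdot n\ne0$. Then $F$ is measurable with respect to each of the two half-spaces of $\theta$, and $\theta F=F$.*

*Proof.* Approximate $F$ by local functions and translate them by large multiples of $\pm v$. This proves the measurability. So $H=F-\theta F$ is measurable in $\{x\cdot n\ge c\}$, and $\theta H=-H$. Therefore $0\le\mathbb E[H\,\theta H]=-\mathbb EH^2$. ∎

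The lemma has three consequences.

**(a)** *If $\mu$ is mirror positive and even-ergodic, then every $\tau_v$ with $v\ne0$ is ergodic.* Suppose $v_1\neq0$. A $\tau_v$-invariant function is invariant under translation by $n^\vee$ whenever $v\cdot n\ne0$. These vectors include $2e_1$ and, for each $j\ge2$, one of $e_1\pm e_j$. They generate the even lattice.

**(b)** *If $\mu$ is mirror positive, reflection positive for the bond mirrors, and ergodic, then it is even-ergodic.* Indeed, a site mirror and an adjacent bond mirror compose to a unit translation.

**(c)** *Reflection positivity of a translation-invariant $\mu$ passes to translation-invariant measures $w\mu$ with bounded density, and to almost every ergodic component of $\mu$.* The density $w$ is translation invariant, so $\theta w=w$ and

$$\mathbb E[wF\,\theta F]=\mathbb E[\sqrt wF\,\theta(\sqrt wF)]\ge0 .$$

For the components, apply this to all such $w$ and to a countable dense family of $F$.

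**The transfer operator.** Take a coordinate direction as time, and let $\theta$ be the reflection in time zero. For a random variable $Y$, write $Y_t$ for its translate by $t$ time units.

On square-integrable functions of the times $t\le0$, the form $\langle F,F'\rangle=\mathbb E[F\,\overline{\theta F'}]$ is positive semidefinite. Let $\mathcal H$ be the associated Hilbert space and $[F]$ the class of $F$. The map $T[F]=[F_{-1}]$ is symmetric. It is a contraction, as one sees by iterating $\|Tb\|^2\le\|b\|\,\|T^2b\|$ and using $\|T^j[F]\|\le\|F\|_{L^2}$.

Multiplication by $e^{i\zeta}$ is unitary on $\mathcal H$ when $\zeta$ is a real function of the time-zero spins. Reflection positivity for the bond mirrors says that $T\ge0$.

**The spectral representation.** In Sections 3 and 4 we assume the hypotheses of Theorem 2 and put $\phi=S-\mathbb ES$. Let $G$ be the covariance function of a scalar component $v\cdot\phi$. For each root $n$ there is a finite positive measure $\nu_n$ on $(-1,1)\times n^\perp$ such that

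$$G(x)=\int\lambda^{|x\cdot n|}e^{ip\cdot x}\,\nu_n(d\lambda,dp),\qquad x\in\mathbb Z^d.\tag{2.1}$$

To see this, equip the semigroup $\{x\in\mathbb Z^d:x\cdot n\ge0\}$ with the involution $x^*=-\theta_{n,0}x$. Reflection positivity says that $G$ is positive definite on it. A bounded positive definite function on an abelian semigroup with involution is a positive mixture of bounded semicharacters [BCR, Theorem 4.2.8]. Here the bounded semicharacters are the functions $\lambda^{x\cdot n}e^{ip\cdot x}$ with $\lambda\in[-1,1]$ and $p\perp n$.

Reflection invariance extends the formula to all $x$. Since $G(jn^\vee)=\int\lambda^{2j}d\nu_n$ and $\tau_{n^\vee}$ is ergodic, there is no mass at $\lambda=\pm1$.

## 3. The two-point function

Put $\boldsymbol\pi=(\pi,\dots,\pi)$, $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, and

$$\varepsilon(t)=2-2\cos t,\qquad P_\lambda(t)=\sum_{j\in\mathbb Z}\lambda^{|j|}e^{ijt}=\frac{1-\lambda^2}{(1-\lambda)^2+\lambda\varepsilon(t)} .$$

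**Proposition 6.** *Let $G:\mathbb Z^d\to\mathbb R$ have a representation (2.1) for every root. Then $G(x)=(2\pi)^{-d}\int_{\mathbb T^d}e^{ik\cdot x}\widehat G(k)\,dk$, where $\widehat G\ge0$ is continuous off $\{0,\boldsymbol\pi\}$. There are $Z,Z'\in[0,\infty)$ such that*

$$|k|^2\widehat G(k)\to Z,\qquad |k|^2\widehat G(\boldsymbol\pi+k)\to Z'\qquad(k\to0),\tag{3.1}$$

*and $G(x)=(Z+(-1)^xZ'+o(1))\mathcal G(x)$.*

*Proof.* By (2.1), $G$ is invariant under permutations and sign changes of the coordinates. The function $(-1)^xG(x)$ also has representations (2.1), so whatever we prove near $k=0$ also holds near $\boldsymbol\pi$.

**Step 1: regularity.** For each root $n$, $G$ is the Fourier transform of the image $\sigma$ of $\nu_n(d\lambda,dp)P_\lambda(t)\,dt/2\pi$ under $(\lambda,p,t)\mapsto p+tn\in\mathbb T^d$. The denominator of $P_\lambda$ is at least $\sin^2t$, so $|P_\lambda'|\le2P_\lambda/|\sin t|$. Put $t_n(k)=k\cdot n^\vee/2$. Integration by parts gives the inequality of measures

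$$|\partial_n\sigma|\le\frac{2\sigma}{|\sin t_n|}\qquad\text{on }\{\sin t_n\ne0\}.\tag{3.2}$$

If $k\notin\{0,\boldsymbol\pi\}$, the roots with $\sin t_n(k)\ne0$ span $\mathbb R^d$. Indeed, if some $k_i\notin\pi\mathbb Z$, they include $e_i$ and one of $e_i\pm e_j$ for each $j\neq i$. Otherwise the coordinates of $k$ take both values $0$ and $\pi$, and these roots include $e_i\pm e_j$ whenever $k_i\ne k_j$.

Thus $|\nabla\sigma|\le C\sigma$ near $k$. The mollifications of $\sigma$ satisfy the same inequality and have bounded mass, so they are uniformly bounded and uniformly Lipschitz near $k$. Also, $\sigma$ has no atoms. Hence it has a density $(2\pi)^{-d}\widehat G$ that is locally Lipschitz off $\{0,\boldsymbol\pi\}$.

**Step 2: lines orthogonal to a mirror.** Let $p\perp n$ with $0<|p|\le1$. Since $d\ge3$, the line $p+\mathbb Rn$ avoids $\{0,\boldsymbol\pi\}$ in $\mathbb T^d$. We claim that

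$$\widehat G(p+tn)=\int P_\lambda(t)\,\nu_p(d\lambda)\tag{3.3}$$

for a finite positive measure $\nu_p$ on $(-1,1)$.

Translations by $2\pi\mathbb Z^d$ change $t_n$ by multiples of $\pi$, and $P_\lambda(t+\pi)=P_{-\lambda}(t)$. So the average of $\widehat G(p'+tn)$ over $p'$ in a small ball of $n^\perp$ around $p$ has the form (3.3). As the ball shrinks, these averages converge uniformly in $t$. Their Fourier coefficients are the moments of the representing measures, so these measures converge weakly on $[-1,1]$. By the Riemann–Lebesgue lemma, the limit $\nu_p$ does not charge $\pm1$. This proves (3.3) for $t\notin\pi\mathbb Z$. Monotone convergence, applied separately to $\lambda>0$ and $\lambda\le0$, gives the remaining $t$.

For $\lambda>0$ we have

$$P_\lambda(t)=\frac{\lambda^{-1}-\lambda}{\varepsilon(t)+s},\qquad s=\frac{(1-\lambda)^2}\lambda .\tag{3.4}$$

For $\lambda\le0$, $P_\lambda$ is nondecreasing on $[0,\pi]$. By Step 1, $\widehat G(p+\frac\pi2n)\le C$ uniformly in $p$. Therefore, for $|t|\le\pi/2$,

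$$0\le\widehat G(p+tn)-g_p(\varepsilon(t))\le C,\qquad g_p(u)=\int\frac{\gamma_p(ds)}{u+s},\qquad g_p(2)\le C,\tag{3.5}$$

with $\gamma_p$ a positive measure on $(0,\infty)$. The function $g_p$ is nonincreasing and $ug_p(u)$ is nondecreasing. If $g_p\not\equiv0$, then $1/g_p$ is concave, because Cauchy–Schwarz gives $2(g_p')^2\le g_pg_p''$.

Taking $n=e_i$ with $|k_i|$ maximal gives $\widehat G(k)\le C|k|^{-2}$ near $0$. The case $p=0$ follows by continuity. For each $k$ the roots with $|t_n(k)|\ge|k|_\infty/2$ span $\mathbb R^d$, so (3.2) gives $|\nabla\widehat G(k)|\le C|k|^{-3}$ near $0$.

Finally, letting $p\to0$ in (3.5) gives

$$\varepsilon(t)\widehat G(te_1)\le\varepsilon(t')\widehat G(t'e_1)+C\varepsilon(t),\qquad0<t<t'\le\pi/2 .$$

Hence $Z=\lim_{t\to0}t^2\widehat G(te_1)$ exists and is finite.

**Step 3: the same limit holds in every direction.** By these bounds, the functions $\delta^2\widehat G(\delta k)$ are precompact as $\delta\to0$ for locally uniform convergence on $\mathbb R^d\setminus\{0\}$. Let $\Gamma$ be a limit point. To prove (3.1) we must show that $\Gamma(k)=Z/|k|^2$.

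We know this on the coordinate axes. By (3.5), for $0\ne p\perp n$ the function $u\mapsto\Gamma(p+\sqrt u\,n)$ is nonincreasing on $[0,\infty)$. If it is positive, its reciprocal is concave. Monotonicity in the coordinate directions gives $\Gamma(k)\le Z/k_i^2$ whenever $k_i\neq0$. This settles the case $Z=0$, so assume $Z>0$.

By symmetry, consider $k$ with $k_1\ge k_j\ge0$ for all $j$. For $j=2,\dots,d$ in turn, move $k$ in the direction $e_1-e_j$ until its $j$-th coordinate vanishes. Each move goes away from the corresponding mirror, and the path ends at $|k|_1e_1$. So $\Gamma(k)\ge\Gamma(|k|_1e_1)>0$. We may therefore set $F=Z/\Gamma$, and $F(k)\ge k_i^2$ for each $i$.

We now use twice the fact that *a nonnegative concave function on $[0,\infty)$ is nondecreasing*.

First apply it to $u\mapsto F(p+\sqrt u\,e_i)-u$. This gives $F(p+te_i)\ge F(p)+t^2$ for $0\neq p\perp e_i$. By induction on the number of nonzero coordinates,

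$$H(k):=F(k)-|k|^2\ge0 .$$

Next apply it to $u\mapsto H(p+\sqrt u\,n)$, which is concave and nonnegative for every root $n$. It follows that $H$ is nondecreasing along the path above. Hence $0\le H(k)\le H(|k|_1e_1)=0$. This proves (3.1).

**Step 4: position space.** Let $M(r)=\sup\{|G(x)|:|x|_\infty\ge r\}$. Take $x$ with $|x|_\infty=r$ large. By symmetry, assume $x_1=r$ and all $x_j\ge0$. Let $n$ be $e_1$ or $e_1+e_j$, and let $|y-x|_\infty\le r/4$. Then $y\cdot n\ge r/2$, and (2.1) gives

$$|G(y+n^\vee)-G(y)|\le\int|\lambda|^{r/2}(1-\lambda^2)\,d\nu_n\le\frac Cr\int\lambda^{2\lceil r/8\rceil}d\nu_n=\frac Cr\,G\big(\lceil r/8\rceil n^\vee\big).$$

These $d$ vectors $n^\vee$ form a basis of the even lattice. So for even $z$ with $|z|\le cr$,

$$|G(x+z)-G(x)|\le C\,\frac{|z|}r\,M(r/8).\tag{3.6}$$

Fix $0<\delta<c$. Let $w$ be the law of the difference of two independent uniform even points in the ball of radius $\delta r/2$. Then $0\le\widehat w\le1$ and $\int\widehat w\le C(\delta r)^{-d}$. Since $\widehat G(k)\le C\operatorname{dist}(k,\{0,\boldsymbol\pi\})^{-2}$, splitting the integral at distance $1/(\delta r)$ gives

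$$\Big|\sum_zw(z)G(x+z)\Big|\le\int\widehat w\,\widehat G\le C(\delta r)^{2-d}.$$

Together with (3.6), this gives $M(r)\le C(\delta r)^{2-d}+C\delta M(r/8)$ for large $r$. Choose $\delta$ with $C\delta\,8^{d-2}\le\frac12$ and iterate. We obtain $M(r)\le Cr^{2-d}$.

By this bound and (3.6), the functions $x/L\mapsto L^{d-2}G(x)$ on each parity class are uniformly bounded and equicontinuous on compact subsets of $\mathbb R^d\setminus\{0\}$. By (3.1), the rescalings of $G$ and of $(-1)^xG$ converge as distributions to $Z\mathcal G$ and $Z'\mathcal G$. So the only possible limits on the even and odd classes are $(Z+Z')\mathcal G$ and $(Z-Z')\mathcal G$. ∎

The matrix $\operatorname{Cov}(S_0,S_x)$ is symmetric, because $x\mapsto-x$ is a product of site mirrors. Polarization therefore gives (1.2), and (3.1) for the matrix spectral density. By Poisson summation and dominated convergence,

$$\operatorname{Var}\Phi_L(f)\to(2\pi)^{-d}\int\overline{\widehat f(k)}\cdot Z\widehat f(k)\,|k|^{-2}dk=Q_Z(f).\tag{3.7}$$

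With bond mirrors we have $T\ge0$, so $G(je_1)$ is nonincreasing in $j\ge0$ for each scalar component. Comparing odd $j$ with $j+1$ gives $Z'=0$.

## 4. The central limit theorem

### 4.1 One direction

Fix a coordinate direction as time. For each $L$, let $\xi=\xi^{(L)}$ and $\eta=\eta^{(L)}$ be centred, square-integrable, $\mathbb R^J$-valued functions of the time-zero spins. For even $\ell$ put

$$W_t=\xi_t-\xi_{t-1}+\eta_t,\qquad D=W_1+\dots+W_\ell,$$

$$\kappa_\ell=\limsup_{L\to\infty}\frac1\ell\sum_{\alpha=1}^J\big\|(1-T^{2\ell})^{-1/2}[\theta D^\alpha]\big\|^2\in[0,\infty].$$

**Lemma 7.** *Assume the following.*

1. *As $L\to\infty$, $(W_t)$ converges in finite-dimensional distributions and in second moments to a stationary process $W^\infty$. This process is ergodic under every nonzero shift, and $\Sigma_\ell:=\ell^{-1}\operatorname{Cov}(W^\infty_1+\dots+W_\ell^\infty)$ converges to a matrix $\Sigma$.*
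2. *$\sup_L\mathbb E|\xi_1-\xi_0|^2<\infty$.*
3. *$\kappa_\ell\to0$ as $\ell\to\infty$ through even integers.*

*Then, for $a\in C_c^\infty(\mathbb R;\mathbb R^J)$, the variable $X_L=L^{-1/2}\sum_ta(t/L)\cdot W_t$ converges in law to $\mathcal N(0,\int a\cdot\Sigma a)$.*

*Proof.* Put

$$a_L(t)=L^{-1/2}a(t/L),\qquad M(t)=\sum_{s\le t}a_L(s)\cdot W_s,\qquad B(t)=e^{iM(t)}.$$

Let $b(t)\in\mathcal H$ be the class of $B(t)$ translated back by $t$ time units. Write $\mathcal E(b)=\|b\|^2-\|Tb\|^2\ge0$.

**Step 1: an energy bound.** We show that

$$\sum_t\mathcal E(b(t))\le C_0\qquad\text{uniformly in }L.\tag{4.1}$$

Summation by parts gives $M(t)=M'(t)+a_L(t+1)\cdot\xi_t$, where

$$M'(t)=\sum_{s\le t}\Big(\big(a_L(s)-a_L(s+1)\big)\cdot\xi_s+a_L(s)\cdot\eta_s\Big).$$

Define $b'(t)$ from $M'$ as $b(t)$ was defined from $M$. The $s$-th summand depends only on the spins at time $s$. Hence $b'(t+1)$ is obtained from $Tb'(t)$ by a unitary operator, and $\mathcal E(b'(t))=\|b'(t)\|^2-\|b'(t+1)\|^2$. Therefore $\sum_t\mathcal E(b'(t))\le1$.

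Now let $b=[F]$ with $|F|\le1$, and let $\zeta$ be a real function of the time-zero spins. The definition of $T$ gives

$$\mathcal E(e^{i\zeta}b)+\mathcal E(e^{-i\zeta}b)-2\mathcal E(b)=\mathbb E\Big[\big(2-2\cos(\zeta_1-\zeta_{-1})\big)F_{-1}\,\overline{\theta(F_{-1})}\Big]\le\mathbb E(\zeta_1-\zeta_{-1})^2 .$$

Apply this with $b=b'(t)$ and $\zeta=a_L(t+1)\cdot\xi$, and sum over $t$. Assumption 2 gives (4.1).

**Step 2: the drift is small.** Fix an even $\ell$. By (4.1), some progression $t_j=t_0+j\ell$, depending on $L$, satisfies $\sum_j\mathcal E(b(t_j))\le C_0/\ell$. Since $1-T^{2\ell}\le\ell(1-T^2)$,

$$\sum_j\big\|(1-T^{2\ell})^{1/2}b(t_j)\big\|^2\le C_0 .$$

Put $\Delta_j=a_L(t_j)\cdot D_{t_j}$. We have $\mathbb E[B(t_j)D^\alpha_{t_j}]=\langle b(t_j),[\theta D^\alpha]\rangle$ and $\ell\sum_j|a_L(t_j)|^2\to\int|a|^2$. Cauchy–Schwarz therefore gives

$$\limsup_{L\to\infty}\sum_j\big|\mathbb E[B(t_j)\Delta_j]\big|\le C\sqrt{\kappa_\ell},\tag{4.2}$$

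with $C$ independent of $\ell$.

**Step 3: the characteristic function.** Only $O(L)$ values of $j$ contribute, and $M(t_{j+1})-M(t_j)-\Delta_j$ has $L^2$ norm $O(L^{-3/2})$. By assumption 1, $|D|^2$ is uniformly integrable as $L\to\infty$. Put $v_j=\mathbb E\Delta_j^2$. Taylor's formula gives, uniformly in $j$,

$$\mathbb EB(t_{j+1})-e^{-v_j/2}\,\mathbb EB(t_j)=i\,\mathbb E[B(t_j)\Delta_j]-\tfrac12\mathbb E\big[B(t_j)(\Delta_j^2-v_j)\big]+o(1/L).$$

Multiply by $c_j=\exp(-\frac12\sum_{j'>j}v_{j'})\le1$ and sum over $j$. The left side telescopes to $\mathbb Ee^{iX_L}-\exp(-\frac12\sum_jv_j)$, and $\sum_jv_j\to\int a\cdot\Sigma_\ell a$. The first terms on the right are controlled by (4.2).

For the second terms, split the indices into groups of $K$ consecutive values. The matrix $L\,c_jB(t_j)\,a_L(t_j)\otimes a_L(t_j)$ is bounded, and within a group it changes by $O(L^{-1/2})$ in $L^1$. By uniform integrability, the sum of the second terms is at most

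$$o(1)+C\,\mathbb E\Big|\frac1K\sum_{j=1}^K\big(D_{j\ell}\otimes D_{j\ell}-\mathbb E[D\otimes D]\big)\Big|$$

in absolute value. As $L\to\infty$, this converges to the corresponding expression for $W^\infty$. That expression tends to zero as $K\to\infty$, by the ergodic theorem. Thus

$$\limsup_{L\to\infty}\Big|\mathbb Ee^{iX_L}-e^{-\frac12\int a\cdot\Sigma_\ell a}\Big|\le C\sqrt{\kappa_\ell}.$$

Let $\ell\to\infty$, and apply the result to all multiples of $a$. ∎

To check assumption 3 we will use, for even $\ell$ and $|\lambda|<1$,

$$[\theta D^\alpha]=(T^\ell-1)[\xi^\alpha]+\sum_{s=1}^\ell T^s[\eta^\alpha],\qquad\frac{(1-\lambda^\ell)^2}{\ell(1-\lambda^{2\ell})}\le\min\Big(1-\lambda,\frac1\ell\Big).\tag{4.3}$$

### 4.2 The first $d-1$ directions

Let $\psi_x=\phi_x-\phi_{x-e_d}$. Its matrix spectral density is $\Psi(k)=\varepsilon(k_d)\widehat G(k)$. This density is integrable, continuous off $\{0,\boldsymbol\pi\}$, and bounded outside every neighbourhood of $\boldsymbol\pi$.

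For $0\le r\le d-1$, a Schwartz function $g:\mathbb R^r\to\mathbb R^N$ and $y\in\mathbb Z^{d-r}$, put

$$Y_L(g,y)=L^{-r/2}\sum_{x\in\mathbb Z^r}g(x/L)\cdot\psi_{(x,y)} .$$

For $r=0$ this means $g\cdot\psi_y$ with $g\in\mathbb R^N$. For $r\ge1$, Poisson summation and bounded convergence give

$$\mathbb E[Y_L(g,y)Y_L(g',y')]\to\int_{\mathbb R^r}\int_{\mathbb T^{d-r}}e^{iq\cdot(y-y')}\,g(x)\cdot\Psi(0,q)g'(x)\,\frac{dq}{(2\pi)^{d-r}}\,dx.\tag{4.4}$$

**Claim.** *For $1\le r\le d-1$, the variables $Y_L(g,y)$ converge jointly to the centred Gaussian family with covariance (4.4).*

*Proof.* We pass from $r$ to $r+1$, for $0\le r\le d-2$. Take $e_{r+1}$ as time. Apply Lemma 7 with $\xi=0$ and $\eta^\alpha=Y_L(g_\alpha,(0,y_\alpha))$, where $y_\alpha\in\mathbb Z^{d-r-1}$.

For $r=0$ the process $W$ does not depend on $L$, and it is ergodic under every shift by (a). For $r\ge1$ it converges, by the induction hypothesis, to a Gaussian process with a spectral density. Such a process is mixing.

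For $|t|\le\pi/2$, the spectral density of $W$ at frequency $t$ is continuous. It converges pointwise to

$$\int_{\mathbb R^r}\int_{\mathbb T^{d-r-1}}e^{iq\cdot(y_\alpha-y_{\alpha'})}\,g_\alpha(x)\cdot\Psi(0,t,q)g_{\alpha'}(x)\,\frac{dq}{(2\pi)^{d-r-1}}\,dx,$$

which is also continuous in $t$. These statements follow from bounded convergence, because $d-r-1\ge1$. So assumption 1 holds, and $\Sigma$ is the value of this matrix at $t=0$. Assumption 2 is trivial.

For assumption 3, let $\nu$ be the spectral measure of $T$ at $[\eta^\alpha]$. Its mass is bounded in $L$, and $f_L(t)=\int P_\lambda(t)\,d\nu$ is the spectral density of $(\eta^\alpha_t)$. By (4.3), we must bound

$$\int\min(1-\lambda,1/\ell)\,(1-\lambda)^{-2}\,d\nu .$$

Fix $0<u\le\frac14$. The region $1-\lambda>u$ contributes at most $C/(\ell u^2)$. If $1-\lambda\le u$, then $(1-\lambda)^{-1}\le C(P_\lambda(0)-P_\lambda(u))$. Moreover $P_\lambda(0)-P_\lambda(u)\ge-Cu^2$ for every $\lambda$. So the region $1-\lambda\le u$ contributes at most $C(f_L(0)-f_L(u))+Cu^2$. Let $L\to\infty$, then $\ell\to\infty$, then $u\to0$. This gives $\kappa_\ell\to0$.

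Lemma 7 now shows that $\sum_\alpha Y_L(g_\alpha\otimes a_\alpha,y_\alpha)$ has the Gaussian limit prescribed by (4.4) at level $r+1$. Sums of such products are dense in $L^2$, and (4.4) controls the error of an $L^2$ approximation. ∎

### 4.3 The last direction

Now take $e_d$ as time. Let each $g_\alpha:\mathbb R^{d-1}\to\mathbb R^N$ have only one nonzero component, with Fourier transform in $C_c^\infty(\mathbb R^{d-1}\setminus\{0\})$. Let $|\nabla'|$ be the Fourier multiplier $|p|$ on $\mathbb R^{d-1}$. Apply Lemma 7 with

$$\xi^\alpha=L^{-\frac{d-1}2}\sum_{x\in\mathbb Z^{d-1}}g_\alpha(x/L)\cdot\phi_{(x,0)},\qquad\eta^\alpha=L^{-\frac{d+1}2}\sum_{x\in\mathbb Z^{d-1}}(|\nabla'|g_\alpha)(x/L)\cdot\phi_{(x,0)} .$$

For large $L$, the Fourier transform of the coefficients of $\xi^\alpha$ is bounded in $L^2$ and supported where $c/L\le|p|\le C/L$. The transform for $\eta^\alpha$ is exactly $|p|$ times it.

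By (3.1), $\mathbb E|\eta|^2=O(1/L)$. Hence $W^\alpha_t=Y_L(g_\alpha,t)+o(1)$ in $L^2$. The Claim gives assumptions 1 and 2. Since $\Psi(0,t)\to Z$ as $t\to0$, we have $\Sigma_{\alpha\alpha'}=\int g_\alpha\cdot Zg_{\alpha'}$.

It remains to check assumption 3. Fix $\alpha$, and in this computation let $\widehat G$ and $Z$ refer to the corresponding scalar component of $\phi$. Let $\nu_p$ be as in (3.3) with $n=e_d$, and put $\omega=|p|$. By (4.3), it suffices to show that

$$\lim_{\ell\to\infty}\limsup_{p\to0}I_\ell(p)=0,\qquad I_\ell(p)=\int\min\Big(1-\lambda,\frac1\ell\Big)\Big(1-\frac{\omega\lambda}{1-\lambda}\Big)^2\nu_p(d\lambda).\tag{4.5}$$

This says that the low-energy spectrum concentrates on the dispersion relation $1-\lambda\approx|p|$. First note that

$$2\int(1-\lambda)\,d\nu_p=\int_{-\pi}^\pi\varepsilon(t)\widehat G(p,t)\,\frac{dt}{2\pi}\le C.\tag{4.6}$$

Fix $0<u\le\frac14$ and let $\omega\le u$. By (4.6), the region $1-\lambda>u$ contributes at most $C/(\ell u)$ to $I_\ell(p)$. For $|t|\le\pi/2$, the same region contributes at most $C/u^2$ to $\widehat G(p,t)$.

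Let $\gamma$ be the image of $(\lambda^{-1}-\lambda)\mathbf 1_{\{1-\lambda\le u\}}\,\nu_p$ under $s=(1-\lambda)^2/\lambda$. It is supported in $(0,2u^2]$. By (3.4),

$$0\le\widehat G(p,t)-\int\frac{\gamma(ds)}{\varepsilon(t)+s}\le\frac C{u^2},\qquad|t|\le\pi/2 .$$

Use this at the three frequencies where $\varepsilon(t)$ equals $0$, $\omega^2$ and $u$. By (3.1), as $p\to0$,

$$\int\frac{\omega^2}s\,d\gamma\to Z,\qquad\int\frac{\omega^2}{s+\omega^2}\,d\gamma\to\frac Z2,\qquad\limsup\int d\gamma\le Z_u .\tag{4.7}$$

Here $Z_u=(u+2u^2)\widehat G(0,t_u)$ with $\varepsilon(t_u)=u$, so $Z_u\to Z$ as $u\to0$.

On the region $1-\lambda\le u$ we have $1-\frac{\omega\lambda}{1-\lambda}=(1-\sqrt\lambda)+\sqrt\lambda\,(1-\omega/\sqrt s)$. Also,

$$\Big(1-\frac\omega{\sqrt s}\Big)^2\le\frac{(s-\omega^2)^2}{s(s+\omega^2)}=1+\frac{\omega^2}s-\frac{4\omega^2}{s+\omega^2}.$$

Since $1-\lambda\le\lambda^{-1}-\lambda$ there, (4.7) gives

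$$\limsup_{p\to0}I_\ell(p)\le\frac C{\ell u}+2u^2Z_u+2(Z_u+Z-2Z).$$

Letting $\ell\to\infty$ and then $u\to0$ proves (4.5).

Lemma 7 therefore applies. Put $h=\sum_\alpha g_\alpha\otimes a_\alpha$ and $f=(|\nabla'|-\partial_d)h$. Summation by parts gives $X_L=\Phi_L(f)+o(1)$ in $L^2$. The symbol of $|\nabla'|-\partial_d$ has modulus $|k|$, so the limiting variance is

$$\int a\cdot\Sigma a=\int h\cdot Zh=Q_Z(f).$$

The functions $h$ are dense in $L^2(\mathbb R^d;\mathbb R^N)$. So the corresponding functions $f$ approximate any Schwartz function in the norm $\|\widehat f/|k|\|_{L^2}$. By (3.7), (F2) follows. This completes the proof of Theorem 2. ∎

## 5. Gibbs measures are mirror positive

We use one standard fact about finite-range continuous interactions on a compact spin space [G, Chapters 15–16]. Let $f$ be a continuous local function. Let $\mathsf P(h)$ be the pressure after $h\sum_x\tau_xf$ is added to the exponent of the Boltzmann weight. If $\mu_0$ and $\mu_h$ are translation-invariant Gibbs measures at parameters $0$ and $h>0$, then

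$$\mu_0(f)\le\mathsf P'(0+)\le\mu_h(f).\tag{5.1}$$

This holds because $\mathsf P$ is convex and such measures define tangents to it.

In this section the support of $\rho$ has nonempty interior. Fix a root $n$, and call $\{x\cdot n=j\}$ plane $j$.

**Lemma 8.** *A Gibbs measure for (1.1) is determined by its marginal on planes $0$ and $1$.*

*Proof.* Let $U$ be the union of planes $-r,\dots,1$, with $r\ge0$. We show that the marginal on $U$ determines the marginal on $U$ together with plane $2$. Repeating this step in both directions proves the lemma.

For $x$ in plane $1$, let $b_x$ be the sum of the spins at the neighbours of $x$ in plane $2$. Let $\Lambda$ be a finite subset of plane $1$, and let $\omega$ be the configuration on $U\setminus\Lambda$. Let $\Pi$ be the law of $(b_\Lambda,\omega)$. By the Gibbs property, the law of $(S_\Lambda,b_\Lambda,\omega)$ is

$$w(S_\Lambda,\omega)\,e^{\beta\sum_{x\in\Lambda}S_x\cdot b_x}\,z(b_\Lambda,\omega)^{-1}\,\rho^{\otimes\Lambda}(dS_\Lambda)\,\Pi(db_\Lambda,d\omega).$$

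Here $w$ and $z$ are continuous positive functions that do not depend on the Gibbs measure. So for every event $E$, the marginal on $U$ determines the entire function

$$S_\Lambda\mapsto\int_{\{\omega\in E\}}e^{\beta\sum_{x\in\Lambda}S_x\cdot b_x}\,z^{-1}\,d\Pi$$

on the support of $\rho^{\otimes\Lambda}$. This support has interior points, so the function is determined everywhere. Uniqueness of the Laplace transform then determines $\Pi$. Hence the joint law of $S_U$ and $(b_x)$ is determined.

If $n=\pm e_i$, the $b_x$ are the spins of plane $2$, and we are done. Otherwise assume by symmetry that $n=e_1+e_2$, and put $v=e_1-e_2$. For $y$ in plane $2$ we have $S_y+S_{y+v}=b_{y-e_2}$. So each difference $S_{y+2jv}-S_y$ is a function of the $b_x$.

The conditional law of a spin given all other spins is at least $c\rho$, for a constant $c>0$. Hence, for each coordinate $a$, almost surely $\limsup_jS^a_{y+2jv}$ equals $\bar s^a:=\max\{s^a:s\in\operatorname{supp}\rho\}$. Therefore

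$$S^a_y=\bar s^a-\limsup_{j\to\infty}\big(S^a_{y+2jv}-S^a_y\big),$$

which recovers plane $2$ from the $b_x$. ∎

**Proposition 9.** *Every translation-invariant Gibbs measure $\mu$ is reflection positive for $\theta=\theta_{n,0}$.*

*Proof.* Let $\mathcal P$ be the set of translation-invariant Gibbs measures that are reflection positive for $\theta$. It is convex and weakly compact. Put $\bar\mu=\frac12(\mu+\theta\mu)$.

Let $f$ be a continuous local function of the spins in planes $0$ and $1$. Add $h\sum_x\tau_x(f+\theta f)$, with $h>0$, to the exponent in (1.1). Consider the resulting model on the torus

$$\mathbb Z^d\big/L\big(\mathbb Zn^\vee\oplus(n^\perp\cap\mathbb Z^d)\big).$$

On this torus $x\cdot n$ is defined modulo $2L$, and $\theta$ fixes planes $0$ and $L$ pointwise. The interaction is $\theta$-invariant, and each of its terms involves at most two consecutive planes. Given the spins on planes $0$ and $L$, the two halves of the torus are therefore independent, and $\theta$ exchanges their laws. So the torus measure is reflection positive, whatever $f$ is.

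Take limit points, first as $L\to\infty$ and then as $h\downarrow0$. This gives $\mu'\in\mathcal P$. By (5.1), $\mu'(f+\theta f)\ge\bar\mu(f+\theta f)$. Both measures are $\theta$-invariant, so $\mu'(f)\ge\bar\mu(f)$.

Thus no continuous local function separates the two-plane marginal of $\bar\mu$ from the compact convex set of two-plane marginals of $\mathcal P$. By the Hahn–Banach theorem, some element of $\mathcal P$ has the same marginal as $\bar\mu$. Lemma 8 gives $\bar\mu\in\mathcal P$. Since $\mu\le2\bar\mu$, consequence (c) of Lemma 5 gives $\mu\in\mathcal P$. ∎

## 6. Proofs of Theorems 1 and 3 and Corollary 4

### 6.1 The amplitude is positive

The next lemma is Mermin's form of the Bogoliubov inequality [Me]. Consider a smooth symmetric nearest-neighbour pair energy $U$. Suppose that $U$ and $\rho$ are invariant under the rotations $e^{tA}$, where $A$ is antisymmetric.

**Lemma 10.** *In a mirror positive, even-ergodic Gibbs measure, for every $v\in\mathbb R^N$,*

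$$(v\cdot A\,\mathbb ES_0)^2\le K\,v\cdot Zv,\qquad K=\mathbb E\Big[\frac{d^2}{dt^2}\Big|_{t=0}U(S_0,e^{tA}S_{e_1})\Big].$$

*Proof.* Let $u\in C_c^\infty(\mathbb R^d)$ be nonzero, and put $I=\int|\nabla u|^2$ and $u_L(x)=L^{1-d/2}u(x/L)$. Let $\mathcal A$ be the derivative at $t=0$ along the flow $S_x\mapsto e^{tu_L(x)A}S_x$. Let $H$ be the energy of the edges that meet the support of $u_L$.

The Gibbs property gives $\mathbb E[\mathcal AF]=\mathbb E[F\,\mathcal AH]$ for smooth local $F$. Taking $F=\mathcal AH$ and using lattice symmetry,

$$\mathbb E(\mathcal AH)^2=\mathbb E[\mathcal A^2H]=K\sum_{\text{edges }xy}(u_L(x)-u_L(y))^2\to KI .$$

Now take $F=\Phi_L(-v\,\Delta u)$. Then $\mathbb E[\mathcal AF]\to(v\cdot A\,\mathbb ES_0)I$, and $\mathbb EF^2\to(v\cdot Zv)I$ by (3.7). Cauchy–Schwarz concludes the proof. ∎

For the model (1.1), $K=\beta\,\mathbb E[AS_0\cdot AS_{e_1}]$.

**Proof of Theorem 3.** Combine Proposition 9, Theorem 2, and Lemma 10 with $v=A\,\mathbb ES_0$. ∎

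### 6.2 Proof of Theorem 1(i)

For $\delta,h\in(0,1)$, consider (1.1) with

$$\rho(ds)\propto e^{hs\cdot\mathbf e}\,\mathbf 1_{\{1\le|s|\le1+\delta\}}\,ds .$$

Let $\mu_{\delta,h}$ be a limit point of the Gibbs measures on the tori $(\mathbb Z/2L\mathbb Z)^d$. It has the following four properties.

1. It is mirror positive, by Proposition 9.
2. It is reflection positive for the bond mirrors, because $e^{\beta s\cdot s'}$ is a positive definite kernel.
3. It satisfies the infrared bound [FSS]: away from $k=0$, the spectral measure of each component is at most $(2\pi)^{-d}\big(\beta\sum_i\varepsilon(k_i)\big)^{-1}dk$.
4. Let $v\perp\mathbf e$ be a unit vector. Let $F$ be a monomial in the spin coordinates, in an orthonormal basis containing $v$, that changes sign when all spins are reflected in $v^\perp$. Let $V$ be the set of sites at which $S_x\cdot v$ appears to an odd power. Then

$$\big|\mathbb E[F\,\tau_zF]\big|\le C_F\sum_{x,y\in V}\mathbb E\big[(S_x\cdot v)(S_{y+z}\cdot v)\big].\tag{6.1}$$

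To prove (6.1), work on the torus and condition on everything except the signs $\sigma_x$ of $S_x\cdot v$. These signs form a ferromagnetic Ising model in zero field. Since $|V|$ is odd, the random-cluster representation gives

$$0\le\langle\sigma_V\sigma_{V+z}\rangle\le\mathbb P(V\leftrightarrow V+z)\le\sum_{x,y\in V}\langle\sigma_x\sigma_{y+z}\rangle .$$

The function $F\sigma_V$ depends only on the conditioned variables, and $|F|\le C|S_x\cdot v|$ for each $x\in V$. Taking expectations gives (6.1).

Let $\mu$ be a limit point of $\mu_{\delta,h}$, first as $\delta\downarrow0$ and then as $h\downarrow0$. Properties 1–4 pass to the limit. So do the Gibbs equations, because their kernels converge uniformly on continuous local functions. Thus $\mu$ is a translation-invariant Gibbs measure of the zero-field O(N) model.

By (5.1), applied to the limits at fixed $h$, we have $\mu(S_0\cdot\mathbf e)\ge m$. By (5.1) and rotation invariance, every translation-invariant zero-field Gibbs measure has mean of norm at most $m$. Hence almost every ergodic component $\mu^*$ of $\mu$ is a Gibbs measure with mean exactly $m\mathbf e$. By (b) and (c), almost every component also satisfies all the hypotheses of Theorem 2, including positivity for the bond mirrors.

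Average (6.1) for $\mu$ over $z$ in a large box. The right side tends to zero, because the components have mean orthogonal to $v$. The average of $\mathbb E[F\,\tau_zF]$ tends to the integral of $\mu^*(F)^2$ over the components. So $\mu^*(F)=0$ almost surely. Apply this to all such $F$ and to a countable dense set of $v$. It follows that almost every component is $O(N-1)$-invariant, and so its matrix $Z$ has the stated diagonal form.

Apply Lemma 10 with $v$ the first coordinate vector of $\mathbb R^N$ and $A$ the generator of rotations in the plane of $v$ and $\mathbf e$. Then $K\le\beta$, so $Z_\perp\ge m^2/\beta$.

Finally, the components have a common mean, so the variance of $\Phi_L(f)$ under $\mu$ is the average of its variances under the components. Property 3 and Fatou's lemma show that the average of $Z_\perp$ is at most $1/\beta$. Hence a set of components of positive measure has $Z_\perp\le1/\beta$, and we choose one of them. ∎

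### 6.3 Proof of Theorem 1(ii)

Let $\langle\cdot\rangle_\Lambda$ be the XY or Villain measure with $\vartheta=0$ outside a finite set $\Lambda$. Let $q:\mathbb Z^d\to\mathbb Z$ have finite support, and put $F=e^{i\sum_xq_x\vartheta_x}$.

By Ginibre's inequality [Gi], $\langle F\rangle_\Lambda$ is real, nonnegative and nonincreasing in $\Lambda$. This also holds for the Villain model, which is a limit of XY models on subdivided graphs (see [DW2]). So the infinite-volume limit is the same along all exhaustions of $\mathbb Z^d$. In particular it is translation invariant.

For a given mirror, choose an exhaustion symmetric under it. The finite-volume measures are then reflection positive. For site mirrors this follows from the Markov property, and for bond mirrors from positive definiteness of the edge weight. The limit is therefore reflection positive for all mirrors.

For fixed $\Lambda$ and large $|z|$, monotonicity gives

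$$\langle F\,\overline{\tau_zF}\rangle\le\langle F\,\overline{\tau_zF}\rangle_{\Lambda\cup(\Lambda+z)}=\langle F\rangle_\Lambda^2 .$$

Letting $\Lambda\uparrow\mathbb Z^d$ shows that the spatial averages of $F$ have variance tending to zero. So the state is ergodic, and by (b) it is even-ergodic.

Theorem 2 gives (F1) and (F2). The symmetry $\vartheta\mapsto-\vartheta$ makes $Z$ diagonal. Lemma 10 gives $m^2\le KZ_\perp$ with $K<\infty$, so $Z_\perp>0$ when $m\neq0$. ∎

### 6.4 Proof of Corollary 4

The plus state of the Ising model is ergodic, and it is the same limit along all exhaustions. As in Section 6.3, it is reflection positive for all mirrors, so Theorem 2 gives (F1) and (F2). At the critical point it is the unique Gibbs measure and has mean zero [ADS]. For $d\ge5$ its two-point function is at least $c|x|^{2-d}$ [DP]. Hence $Z>0$. ∎
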